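\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\title[Lax-Oleinik type operators along sets of times]{Lax-Oleinik type operators along arbitrary sets of times for time-periodic positive definite Lagrangian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Wang and Yan proved that, for a time-periodic positive definite Lagrangian, the minimum of the Lax-Oleinik semigroup over the times $n\le k\le 2n$ converges to a backward weak KAM solution. We determine all sequences of sets of times with this property: they are those which tend to infinity and eventually meet every Bohr set. For the necessity we realize every minimal rotation of a torus as a limit set of the Lax-Oleinik semigroup of a $C^\infty$ Lagrangian, which answers a question of Charfi. The same construction gives a time-independent $C^\infty$ Lagrangian whose Mather quotient is not totally disconnected, and so answers a problem of Mather in the negative.
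\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold and $L:TM\times\R\to\R$ a $C^\infty$ Lagrangian. We work under the hypotheses of Mather \cite{Mat91}:

\begin{itemize}
\item[(H1)] \textbf{Periodicity}. $L(x,v,t+1)=L(x,v,t)$.
\item[(H2)] \textbf{Positive Definiteness}. $\partial^2L/\partial v^2>0$ everywhere.
\item[(H3)] \textbf{Superlinear Growth}. $L(x,v,t)/|v|\to+\infty$ as $|v|\to+\infty$, uniformly in $(x,t)$.
\item[(H4)] \textbf{Completeness}. Solutions of the Euler-Lagrange equation exist for all time.
\end{itemize}

We normalize the Ma\~n\'e critical value to be $c(L)=0$. The Lax-Oleinik (L-O) operators are
\[
T_tu(x)=\inf_{\gamma(t)=x}\Big\{u(\gamma(0))+\int_0^tL(\gamma,\dot\gamma,s)\,ds\Big\},\qquad u\in C(M,\R).
\]
If $L$ does not depend on time, $T_tu$ converges as $t\to+\infty$ by a theorem of Fathi \cite{Fat}. Fathi and Mather \cite{FM} showed that $T_nu$ may diverge in the time-periodic case. Wang and Yan \cite{WY} recovered convergence by taking a minimum over many times. They proved that $\min_{n\le k\le2n}T_{k+\tau}u(x)$ converges uniformly to the backward weak KAM solution
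\begin{equation}\label{ubar}
\bar u(x,\tau)=\min_{y\in M}\big(u(y)+h_{0,\tau}(y,x)\big),
\end{equation}
where $h_{0,\tau}$ is the extended Peierls barrier. In \cite{WY2} they studied the rate of convergence when the Aubry set is one hyperbolic periodic orbit.

Which sets of times can replace $[n,2n]$ depends on how $T_nu$ can oscillate. On the circle it is asymptotically periodic, by Bernard and Roquejoffre \cite{BR}. Charfi proved that $T_1$ is an isometry on its limit sets \cite{Ch1}, and constructed recurrent non-periodic solutions in every dimension at least two \cite{Ch2}. The limit sets in \cite{Ch2} are factors of odometers, and it is asked there whether more intricate dynamics can occur. In this paper we show that all torus rotations occur, and we deduce the exact class of sets of times for which the theorem of Wang and Yan holds.

\subsection{Time-periodic case}

\begin{definition}
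For a nonempty set $S$ of positive integers and $\tau\in[0,1]$, let
\[
\tilde T^\tau_Su(x)=\inf_{k\in S}T_{k+\tau}u(x).
\]
\end{definition}

Write $\T=\R/\Z$, and let $\|\alpha\|$ be the distance from $\alpha\in\T^m$ to $0$ in the maximum norm. A \emph{Bohr set} is a set
\[
\mathcal N(\alpha,l,\varepsilon)=\{k\in\Z:\ \|(k-l)\alpha\|<\varepsilon\},\qquad m\ge1,\ \alpha\in\T^m,\ l\in\Z,\ \varepsilon>0 .
\]
Our main result is the following.

\begin{theorem}\label{th1}
Let $(S_n)$ be a sequence of nonempty sets of positive integers. The following statements are equivalent.
\begin{itemize}
\item[(1)] $\min S_n\to+\infty$, and each Bohr set meets $S_n$ for all large $n$.
\item[(2)] For every $M$ and every $L$ as above, $\tilde T^\tau_{S_n}u(x)\to\bar u(x,\tau)$ uniformly in $(x,\tau)\in M\times[0,1]$ and in $u\in C(M,\R)$.
\item[(3)] For every $L$ as above on a torus, every $u$ and every $x$, we have $\tilde T^0_{S_n}u(x)\to\bar u(x,0)$.
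\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
For $S_n=\{p_n,p_n+1,\dots,q_n\}$, statement \textup{(2)} holds if and only if $p_n\to+\infty$ and $q_n-p_n\to+\infty$.
\end{corollary}

Thus the length of the interval may grow arbitrarily slowly. In the other direction, the sets
\[
S_n=\{n\le k\le2n:\ \|k\sqrt2\|\ge10^{-3}\}
\]
keep more than $99\%$ of the times used in \cite{WY} for large $n$, and they eventually meet every residue class. Nevertheless convergence fails along them for some smooth $L$.

The implication (1)$\Rightarrow$(2) is a compactness argument. Most of the work goes into (3)$\Rightarrow$(1), which rests on the next theorem. Here $F_n(x,y)$ is the minimal action from $x$ to $y$ on the time interval $[0,n]$, and $h=h_{0,0}$.

\begin{theorem}\label{th2}
Let $m\ge1$ and $\alpha\in\T^m$. There are a $C^\infty$ Lagrangian on a torus $M$ of dimension $154m$, satisfying \textup{(H1)--(H4)} and $c(L)=0$, points $x_k\in M$ $(k\in\Z)$ and a constant $c>0$ such that
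\begin{equation}\label{key}
h(x_0,x_l)=0,\qquad F_n(x_k,x_l)\ge c\,\|(n+k-l)\alpha\|
\end{equation}
for all $k,l\in\Z$ and $n\ge1$. If $\Z\alpha$ is dense in $\T^m$, there is moreover a continuous injective map $\T^m\to C(M,\R)$, $\phi\mapsto w_\phi$, with $T_1w_\phi=w_{\phi+\alpha}$.
\end{theorem}

So $T_tw_0$ is a quasi-periodic viscosity solution of the Hamilton-Jacobi equation, and its limit set under $T_1$ is a torus carrying the rotation by $\alpha$. This answers the question in \cite{Ch2}.

\begin{remark}
Theorem \ref{th1} concerns all Lagrangians at once. A given Lagrangian may admit more sequences $(S_n)$. We do not determine the admissible sequences for a fixed manifold, and we have not tried to minimize dimensions.
\end{remark}

\subsection{Time-independent case}

Let $L_a$ be a time-independent Lagrangian satisfying (H2) and (H3), with Peierls barrier $h^a$. On the projected Aubry set $\{h^a(x,x)=0\}$, the function $\delta_M(x,y)=h^a(x,y)+h^a(y,x)$ is a pseudo-metric. The associated compact metric space is the \emph{Mather quotient}.

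Mather \cite{Mat04} gave examples of finite smoothness in which this space contains an interval. He asked whether it is totally disconnected whenever $L_a$ is $C^\infty$; see ``Mather's Problem'' in \cite{FFR}. The answer is yes in dimension at most three \cite{Mat03,FFR}, and for mechanical Lagrangians \cite{Sor,FFR}. To our knowledge the general case has remained open.

\begin{theorem}\label{th3}
There is a time-independent $C^\infty$ Lagrangian on a torus of dimension $309$, satisfying \textup{(H2)} and \textup{(H3)}, whose Mather quotient has a connected component with more than one point. This quotient has positive one-dimensional Hausdorff measure.
\end{theorem}

Our construction borrows three ideas. As in the examples of Whitney \cite{Whi} and Mather \cite{Mat04}, high dimension is used to make the weight of a digit smaller than the square of the scale at which it is stored. Stacks of symbols are encoded by piecewise affine maps, as in Moore \cite{Moo}. Digits are moved on a Tower of Hanoi schedule, in the spirit of the real-time counters of Vit\'anyi and Seiferas \cite{Vit,SV}. The schedule brings every digit regularly to scale one. This is why the Lagrangian needs no structure at small scales and can be $C^\infty$.

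Section 2 fixes notation. In Section 3 we prove the convergence statement of Theorem \ref{th1}. Section 4 contains the construction. In Section 5 we complete the proofs of Theorems \ref{th2}, \ref{th1} and \ref{th3}.

\section{Notation and terminology}

For $t>0$ let $F_t(x,y)$ be the infimum of $\int_0^tL(\gamma,\dot\gamma,s)\,ds$ over absolutely continuous curves from $x$ to $y$. Then
\[
T_tu(x)=\min_y\big(u(y)+F_t(y,x)\big),\qquad h_{0,\tau}=\liminf_{k\to+\infty}F_{k+\tau},
\]
where $k$ runs over the integers. We use the following standard facts \cite{Mat93,Ber,Ch1}. The functions $F_k$, $k\ge1$, are uniformly bounded, and they are $\Lambda$-Lipschitz in each variable with $\Lambda$ independent of $k$. The operators $T_t$ are non-expansive for $\|\cdot\|_\infty$, commute with infima, and satisfy $T_{k+t}=T_t\circ T_k$ for integers $k\geq0$.

We also use three facts on a compact abelian group $G$ \cite{HR}.
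\begin{itemize}
\item Continuous characters separate the points of $G$.
\item A continuous homomorphism from $G$ onto a compact group is open.
\item A continuous character which is trivial on the identity component $G^0$ has finite image.
\end{itemize}

Intervals of discrete times are intervals of integers, $v_2$ is the $2$-adic valuation, and $C$ denotes constants which may change from line to line.

\section{The L-O operator along sets of times: convergence}

\subsection{The limit group}

The next proposition is an instance of the classical description of limit sets of non-expansive maps \cite{DS}; compare \cite{BR,Ch1}. We include the short proof.

\begin{proposition}\label{group}
There are a compact abelian group $G$ with an invariant metric $D$, a homomorphism $\iota:\Z\to G$, and an isometric embedding $g\mapsto E_g$ of $G$ into $C(M\times M,\R)$ such that:
\begin{itemize}
\item[(1)] $\{\iota(k):k\ge N\}$ is dense in $G$ for every $N$;
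\item[(2)] $\|F_k-E_{\iota(k)}\|_\infty\to0$ as $k\to+\infty$, and $h=\min_{g\in G}E_g$;
\item[(3)] $T_1(E_g(x,\cdot))=E_{g+\iota(1)}(x,\cdot)$.
\end{itemize}
In particular,
\begin{equation}\label{metric}
D(\iota(k),\iota(l))=\lim_{n\to+\infty}\|F_{n+k}-F_{n+l}\|_\infty .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal R$ be the operator on $C(M\times M,\R)$ which applies $T_1$ in the second variable. It is non-expansive and $\mathcal RF_k=F_{k+1}$. By the Arzel\`a-Ascoli theorem, the set $\Omega$ of limit points of $(F_k)$ is nonempty and compact, $\mathcal R\Omega=\Omega$, and $h$ is the pointwise minimum of $\Omega$. A non-expansive map of a compact metric space onto itself is an isometry, so $\mathcal R$ is a bijective isometry of $\Omega$.

Choose $k_i\to+\infty$ such that $F_{k_i}\to E'$ and $\mathcal R^{-k_i}E'\to E$ in $\Omega$. Then
\[
\|F_{k_i}-\mathcal R^{k_i}E\|_\infty\le\|F_{k_i}-E'\|_\infty+\|\mathcal R^{-k_i}E'-E\|_\infty\to0 .
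\]
The sequence $\|F_k-\mathcal R^kE\|_\infty$ is non-increasing, so it tends to $0$. Hence $\{\mathcal R^kE:k\ge N\}$ is dense in $\Omega$ for every $N$.

The pseudo-metric $\|\mathcal R^kE-\mathcal R^lE\|_\infty$ on $\Z$ is translation invariant. Its Hausdorff completion is therefore an abelian group $G$, and $\iota(k)\mapsto\mathcal R^kE$ extends to an isometry of $G$ onto $\Omega$. All assertions follow.
\end{proof}

\subsection{Uniform convergence}

\begin{proof}[Proof of Theorem \ref{th1}, \textup{(1)$\Rightarrow$(2)}]
By equicontinuity, $\inf_{k\ge N}F_k\to h$ uniformly as $N\to+\infty$. Applying $T_\tau$ gives $h_{0,\tau}(y,\cdot)=T_\tau(h(y,\cdot))$. Since $T_\tau$ is non-expansive and commutes with infima,
\begin{equation}\label{reduce}
|\tilde T^\tau_Su(x)-\bar u(x,\tau)|\le\big\|\inf_{k\in S}F_k-h\big\|_\infty
\end{equation}
for all $u,x,\tau$ and $S$.

Fix $\varepsilon>0$. Characters separate points and $G$ is compact. So there are a continuous homomorphism $\chi:G\to\T^m$ and $\varepsilon'>0$ such that $\|\chi(g)\|<\varepsilon'$ implies $D(g,0)<\varepsilon$. Put $\alpha=\chi(\iota(1))$, and choose a finite $\varepsilon$-dense set $\iota(l_1),\dots,\iota(l_r)$ in $G$.

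For large $n$, the set $S_n$ meets every $\mathcal N(\alpha,l_j,\varepsilon')$, so $\iota(S_n)$ is $2\varepsilon$-dense in $G$. Also $\|F_k-E_{\iota(k)}\|_\infty<\varepsilon$ for all $k\in S_n$, because $\min S_n\to+\infty$. Since $h=\min_gE_g$, the right side of \eqref{reduce} with $S=S_n$ is at most $3\varepsilon$.
\end{proof}

\section{A Lagrangian with a prescribed frequency}

In this section $m=1$ and $\alpha\in[0,1)$. We first outline the construction.

A machine with three stacks stores a phase in base $256$ and adds $\alpha$ to it at each step. The $j$-th digit is handled once every $2^{j+1}$ steps and is never buried under more than $j$ records. The machine is realized by a diffeomorphism which is affine on finitely many boxes. Corrupting the $j$-th digit requires an error of order $6^{-j}$, hence an action of order $36^{-j}$. The machine recovers within $O(4^j)$ steps, during which the phase drifts by $O(256^{-j})$ per step. As $4\cdot36<256$, the total drift is bounded by a constant times the action.

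The digits of $\alpha$ are also stored in the stacks, where they too could be corrupted. Nine auxiliary adders are included to check them.

\subsection{The machine}

Write
\[
\alpha=\sum_{j\ge0}\bar b_j\,512^{-j-1},\qquad \bar b_j\in\{0,\dots,511\}.
\]
For $b\in\{0,\dots,511\}$ put $b^0=b$, and let $b^1,\dots,b^9\in\{0,1\}$ be the binary digits of $b$. Set $\beta_0=256$, $\beta_1=\dots=\beta_9=2$, and
\[
\alpha_i=\sum_{j\ge0}\bar b_j^{\,i}\,(2\beta_i)^{-j-1},\qquad 0\le i\le9 .
\]
Thus $\alpha_0=\alpha$.

A \emph{record} is a tuple $(e,p,b,a^0,\dots,a^9,\kappa^0,\dots,\kappa^9)$ with
\[
e\in\{0,1\},\quad p\in\{\pm1\},\quad 0\le b<512,\quad 0\le a^i<\beta_i,\quad 0\le\kappa^i\le3,
\]
all entries being integers. There are $2^{48}$ records, and we identify them with the points of $\{0,1\}^{48}$.

The three stacks are indexed by $\Z/3\Z$. The step at time $t$ depends only on $t\bmod6$ and on the top records $R_0,R_1,R_2$. Its \emph{sign} is
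\[
\sigma=1\ \text{ if $t$ is odd},\qquad \sigma=p(R_t)\ \text{ if $t$ is even}.
\]
The step \emph{removes} the record $R=R_{t-\sigma}$ from stack $t-\sigma$. It pushes a new record $W$ on stack $t+\sigma$, which \emph{covers} $R'=R_{t+\sigma}$. Stack $t$ is not changed. The new record is defined by
\begin{gather}
e(W)=1-e(R),\qquad b(W)=b(R),\qquad
p(W)=\begin{cases}-\sigma,&e(W)=0,\\ p(R'),&e(W)=1,\end{cases}\label{rule1}\\
a^i(W)+\beta_i\kappa^i(W)=a^i(R)+b^i(R)+e(W)\kappa^i(R').\label{rule2}
\end{gather}
The right side of \eqref{rule2} is at most $3\beta_i+1<4\beta_i$, so $W$ is a record. The \emph{outputs} of the step are $o^i=\kappa^i(W)$ if $t$ is odd, and $o^i=0$ if $t$ is even.

\subsection{The diffeomorphism and the Lagrangian}

For a record $R$ and $y\in\R^{48}$, let
\[
P_R(y)=\tfrac13(y+2R),\qquad Q_R=P_R([0,1]^{48}).
\]
A superscript $+$ denotes the closed $\frac1{12}$-neighbourhood in the maximum norm $|\cdot|_\infty$. Distinct cubes $Q_R^+$ are at distance at least $\frac16$, and $P_W(Q_R^+)\subset Q_W^+$ for all $R,W$.

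We use coordinates
\[
(\xi,y_0,y_1,y_2,r^1,\dots,r^9)\in\R\times(\R^{48})^3\times\R^9=\R^{154}.
\]
For $\nu=(t,R_0,R_1,R_2)$ with $t\in\{0,\dots,5\}$, let
\[
\B_\nu=[2t,2t+1]\times Q_{R_0}\times Q_{R_1}\times Q_{R_2}\times[0,12]^9,\qquad \B=\bigcup_\nu\B_\nu .
\]
The boxes $\B^+_\nu$ are pairwise disjoint. A point of $\B^+_\nu$ is said to have \emph{clock} $t$ and top records $R_0,R_1,R_2$.

Define an affine map $f_\nu$ on $\B_\nu^+$ by performing the corresponding step:
\[
y_{t-\sigma}\mapsto P_R^{-1}(y_{t-\sigma}),\quad y_{t+\sigma}\mapsto P_W(y_{t+\sigma}),\quad y_t\mapsto y_t,\quad r^i\mapsto r^i+\alpha_i-o^i .
\]
On the coordinate $\xi$, let $f_\nu$ be an increasing affine map of $[2t,2t+1]^+$ into $[2t',2t'+1]$, where $t'=t+1\bmod 6$. We choose these last maps with disjoint images for distinct $\nu$. Then the boxes $f_\nu(\B_\nu^+)$ are pairwise disjoint, and each $f_\nu$ has a positive diagonal linear part.

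The maps $f_\nu$ extend to the time-one map of a smooth isotopy. To see this, shrink each $\B_\nu^+$ about its centre to a tiny cube. Translate these cubes, keeping them disjoint, to the centres of the boxes $f_\nu(\B_\nu^+)$; this is possible in dimension at least two. Then expand them onto those boxes. Parametrize this motion smoothly by $t\in[0,1]$, at rest near both ends, and cut off its velocity field outside small neighbourhoods of the moving boxes.

We obtain a compactly supported $C^\infty$ vector field $X(x,t)$, which we extend $1$-periodically in $t$. We regard it as a field on a flat torus $M=\R^{154}/\lambda\Z^{154}$, with $\lambda$ so large that distances are unchanged on a cube containing all the moving boxes and the support of $X$. Let $\varphi_t$ be its flow from time $0$ to time $t$. Then $f=\varphi_1$ equals $f_\nu$ on $\B^+_\nu$.

Choose $V\in C^\infty(M)$ with $V\ge0$ and $V^{-1}(0)=\B$. Choose a smooth $\psi\ge0$, supported in $(0,1)$ and equal to $1$ on $[\frac13,\frac23]$. Define a smooth $1$-periodic potential by $U(\varphi_t(x),t)=\psi(t)V(x)$ for $t\in[0,1]$, and let
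\begin{equation}\label{lag}
L(x,v,t)=\tfrac12|v-X(x,t)|^2+U(x,t).
\end{equation}
Conditions (H1)--(H3) are clear. The momentum $\mathbf p=v-X$ satisfies $|\dot{\mathbf p}|\le C(1+|\mathbf p|)$ along solutions, which gives (H4).

\subsection{Pseudo-orbits}

A \emph{pseudo-orbit} is a sequence $(z_t)_{t\in\Z}$ in $\B^+$ such that $z_t$ has clock $t\bmod6$ and
\[
\delta_t:=|z_{t+1}-f(z_t)|_\infty\le6^{-3}.
\]
Fix a pseudo-orbit. We write $\sigma_t$, $W_t$, $o^i_t$ for the sign, the new record and the outputs of the step performed at $z_t$. The entries of $W_t$ are written $e_t,p_t,b_t,a_t^i,\kappa_t^i$.

Records are read from the points $z_t$, so a record read from a stack need not be the one written there. The first lemma shows that it is, when the errors are small.

\begin{lemma}\label{memory}
Suppose that step $s$ pushes $W$ on a stack whose coordinate at time $\tau$ is $y(\tau)$, and let $t>s$. On this stack, suppose that the number of pushes minus the number of removals among the steps $s+1,\dots,\tau-1$ lies in $[0,j]$ for all $s<\tau\le t$, and is $0$ for $\tau=t$. Suppose also that $\delta_\tau\le\delta$ for $s\le\tau<t$, where $(t-s)3^j\delta<\frac16$. Then
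\[
|y(t)-P_W(y(s))|_\infty\le(t-s)3^j\delta ,
\]
and the top record of this stack at time $t$ is $W$.
\end{lemma}

\begin{proof}
The estimate implies the last assertion, since $P_W(y(s))\in Q_W^+$ and distinct cubes are at distance at least $\frac16$. We prove the estimate by induction on $j$.

Step $s$ contributes an error at most $\delta$. The steps $s+1,\dots,t-1$ split into steps which do not touch the stack, each moving $y$ by at most $\delta$, and blocks $[s',t']$ running from a push to the matching removal. There are no blocks if $j=0$.

For a block, the induction hypothesis with $j-1$ shows that step $t'$ removes $W_{s'}$. It therefore applies $P_{W_{s'}}^{-1}$, and
\[
|y(t'+1)-y(s')|_\infty\le3(t'-s')3^{j-1}\delta+\delta\le(t'+1-s')3^j\delta .
\]
Adding these bounds proves the estimate.
\end{proof}

Given an even integer $\zeta$, call $\ell(t)=v_2(t-\zeta)$ the \emph{level} of the time $t$. If $t$ has finite level $j$, exactly one of $t\pm2^j$ has level $j+1$, and the other has higher level.

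\begin{definition}
An interval $I$ is \emph{$J$-regular} if, for some even $\zeta$, every $t\in I$ of level $j\le J$ satisfies:
\begin{itemize}
\item[(R1)] $\sigma_t=(-1)^j$;
\item[(R2)] the record removed at time $t$ is $W_{t-2^{j+1}}$;
\item[(R3)] $e_t=1$ if and only if $\ell(t-2^j)=j+1$;
\item[(R4)] if $e_t=1$ and $j<J$, the record covered at time $t$ is $W_{t-2^j}$.
\end{itemize}
\end{definition}

An \emph{arc of level $j$} is an interval $[t,t+2^{j+1}]$ with $\ell(t)=j$. Its \emph{colour} is its midpoint $t+2^j$ modulo $3$. Since $(-1)^j\equiv2^j\pmod3$, condition (R1) has the following meaning. Step $t$ pushes on the stack given by the colour of the arc starting at $t$, and removes from the stack given by the colour of the arc ending at $t$. We shall use repeatedly that
\begin{equation}\label{mid}
\text{the only time of level $>j$ in an arc of level $j$ is its midpoint.}
\end{equation}

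The next lemma says that the machine finds its schedule from any initial state.

\begin{lemma}\label{sync}
If $\delta_t\le6^{-J-2}$ for all $t\in[s,s']$, then $[s+5\cdot2^J,s']$ is $J$-regular.
\end{lemma}

\begin{proof}
Put $s_J=s+5\cdot2^J$. We argue by induction on $J$, considering only times up to $s'$. If $J=0$, start with $\zeta=0$ and put $s^*=s$; then (R1) holds by the definition of the sign. If $J\ge1$, start with a $\zeta$ for which $[s_{J-1},s']$ is $(J-1)$-regular, and put $s^*=s_{J-1}+2^{J-1}$.

Step 1. Let $J\geq1$ and let $t\ge s^*$ have level $J$. The time $t-2^j$ has level $j$ for $0\le j<J$. By (R3), $e_{t-2^{J-1}}=0$. So \eqref{rule1} and (R1) give $p_{t-2^{J-1}}=(-1)^J$.

For $j<J-1$ we have $e_{t-2^j}=1$ by (R3), and the record covered at time $t-2^j$ is $W_{t-2^{j+1}}$ by (R4). The entry $p$ is thus copied along these times, and $p_{t-1}=(-1)^J$. Step $t-1$ pushes on stack $t$. By Lemma \ref{memory}, $W_{t-1}$ is on top of that stack at time $t$. Hence $\sigma_t=(-1)^J$, which is (R1).

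Step 2. Let $t\ge s^*$ have level $J$, and put $\mu=t+2^J$. Step $t$ pushes $W_t$ on stack $\mu$. Step $\mu$ does not touch stack $\mu$, whatever its sign. All other times strictly between $t$ and $t+2^{J+1}$ have level less than $J$ and satisfy (R1).

No arc of colour $\mu$ and level less than $J$ contains $t$, by \eqref{mid} and because $t\not\equiv\mu\pmod3$. Let $t<t'\le t+2^{J+1}$. It follows that pushes minus removals on stack $\mu$, among the steps $t+1,\dots,t'-1$, equals the number of arcs $[\tau,\tau']$ of colour $\mu$ and level less than $J$ with $\tau<t'\le\tau'$. There is at most one such arc of each level, so this number lies in $[0,J]$.

The number is $0$ for $t'=t+2^{J+1}$, since such an arc would have midpoint $t'\not\equiv\mu$. If $J\ge1$, it is also $0$ for $t'=t+2^{J-1}$. Indeed, such an arc would have midpoint $t$ if its level is $J-1$, and midpoint $t'$ otherwise, and neither is congruent to $\mu$.

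Since $2^{J+1}3^J6^{-J-2}<\frac16$, Lemma \ref{memory} shows that $W_t$ is on top of stack $\mu$ at both of these times. By (R1) it is removed at time $t+2^{J+1}$ and, if $J\ge1$, covered at time $t+2^{J-1}$. As $s^*+2^{J+1}\le s_J$, this proves (R2) for level $J$ and (R4) for level $J-1$ on $[s_J,s']$.

Step 3. By (R2) and \eqref{rule1}, $e_t$ alternates along the times of level $J$ in $[s_J,s']$. The condition $\ell(t-2^J)=J+1$ alternates as well. Replacing $\zeta$ by $\zeta+2^{J+1}$ reverses this condition and changes no level $\le J$. One of the two choices therefore gives (R3).
\end{proof}

\subsection{The phase}

Suppose that $(t-2^{J+1},t]$ is $J$-regular. For $j\le J$ let $t_j$ be the last time $\le t$ of level $j$. For $0\le i\le9$ define
\begin{equation}\label{phase}
\Theta^i_J(t)=\sum_{j=0}^J\beta_i^{-j-1}\Big(a^i_{t_j}+b^i_{t_j}\frac{t-t_j}{2^{j+1}}+\beta_i\kappa^i_{t_j}\mathbf 1_{\{j\ge1,\ t-t_j<2^{j-1}\}}\Big).
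\end{equation}
The last term in the bracket is a carry which has not yet been passed on.

The times of level $0$ are the odd ones, and (R3) at one time of level $j$ determines the times of level $j+1$. So $\Theta^i_J(t)$ does not depend on the choice of $\zeta$. It depends only on the parity of $t$ and on the sequence of records written during $(t-2^{J+1},t]$.

Each bracket lies in $[0,6\beta_i]$. Hence, whenever these quantities are defined,
\begin{equation}\label{tail}
0\le\Theta^i_J\le12,\qquad 0\le\Theta^i_{J'}-\Theta^i_J\le12\beta_i^{-J-1}\quad(J'\ge J).
\end{equation}
If $\Theta^i_J(t)$ is defined for all $J$, we denote its limit by $\Theta^i_\infty(t)$.

\begin{lemma}\label{incr}
If $[t-2^{J+1},t]$ is $J$-regular, then
\[
\Theta^i_J(t)-\Theta^i_J(t-1)=\omega^i_J-o^i_t+\rho^i_t,\qquad \omega^i_J=\sum_{j=0}^Jb^i_{t_j}(2\beta_i)^{-j-1}.
\]
Here $0\le\rho^i_t\le3\beta_i^{-J-1}$, and $\rho^i_t=0$ unless $\ell(t)=J$ and $e_t=1$.
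\end{lemma}

\begin{proof}
We omit the index $i$ and compute the change of each bracket in \eqref{phase} from $t-1$ to $t$.

Suppose $j=\ell(t)$, and let $R,R'$ be the records removed and covered at time $t$. By (R2), the old bracket is $a(R)+b(R)(1-2^{-j-1})$. The new one is $a_t+\beta\kappa_t-\beta o_t$. By \eqref{rule1} and \eqref{rule2}, the change is
\[
b_t2^{-j-1}+e_t\kappa(R')-\beta o_t .
\]
Note that $o_t=0$ unless $\ell(t)=0$.

Suppose $j\ne\ell(t)$. Then $t_j$ is unchanged, and the middle term increases by $b_{t_j}2^{-j-1}$. The last term drops by $\beta\kappa_{t_j}$ if $j\ge1$ and $t=t_j+2^{j-1}$, and is otherwise unchanged. By (R3), the drop occurs exactly when $\ell(t)=j-1$ and $e_t=1$. In that case $R'=W_{t_j}$ by (R4). After multiplication by the weights, the drop cancels the term $e_t\kappa(R')$ in bracket $j-1$.

The term $e_t\kappa(R')$ thus survives only when $\ell(t)=J$, and it then gives $\rho_t$.
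\end{proof}

Call a time $t$ \emph{$J$-quiet} if
\[
\delta_s\le6^{-J-3}\qquad\text{for all } s\in[t-4^{J+6},t].
\]
Every time is $0$-quiet, and a $(J+1)$-quiet time is $J$-quiet.

\begin{lemma}\label{freq}
If $t$ is $J$-quiet, then $\Theta^0_J(t)$ and $\Theta^0_J(t-1)$ are defined, and
\[
\|\Theta^0_J(t)-\Theta^0_J(t-1)-\alpha\|\le4\cdot256^{-J-1}.
\]
\end{lemma}

\begin{proof}
Let $N=4^{J+5}$. By Lemma \ref{sync}, the interval $[t-N-2^{J+2},t]$ is $(J+1)$-regular. By (R2) and \eqref{rule1}, on this interval $b_\tau$ takes a constant value $b_{(j)}$ along each level $j\le J+1$. We claim that $b_{(j)}=\bar b_j$ for $j\le J$.

Fix $1\le i\le9$. All sums below are over $t-N<\tau\le t$. The coordinate $r^i$ stays in $[0,12]^+$, so
\[
\Big|N\alpha_i-\sum o^i_\tau\Big|\le13+N6^{-J-3}.
\]
Now apply Lemma \ref{incr} with $J+1$ in place of $J$. The remainder $\rho^i_\tau$ vanishes outside one residue class modulo $2^{J+3}$, so $\sum\rho^i_\tau\le\frac38N4^{-J-1}$. With \eqref{tail} this gives
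\[
\Big|N\omega^i_{J+1}-\sum o^i_\tau\Big|\le12+\tfrac38N4^{-J-1}.
\]
Consequently
\[
|\alpha_i-\omega^i_{J+1}|\le\Big(\frac{25}{256}+\frac{4}{216}+\frac38\Big)4^{-J-1}<\frac12\,4^{-J-1}.
\]
Both $\alpha_i$ and $\omega^i_{J+1}$ are given by expansions in base $4$ with digits $0$ and $1$. If the digits first differed at an index $j\le J$, the two numbers would differ by at least $\frac23\,4^{-j-1}$. Hence $b^i_{(j)}=\bar b^{\,i}_j$ for all $j\le J$ and $1\le i\le9$, which proves the claim.

It follows that $|\omega^0_J-\alpha|\le512^{-J-1}$. Since $o^0_t$ is an integer, Lemma \ref{incr} gives the result.
\end{proof}

We can now bound the drift of the phase. An \emph{orbit in $\B$} is a sequence $(x_t)_{t\in\Z}$ in $\B$ with $x_{t+1}=f(x_t)$. After a shift of the index, it is a pseudo-orbit with no errors.

\begin{proposition}\label{drift}
Let $(x_t)$ be an orbit in $\B$, indexed in this way. Let $(z_t)$ be a pseudo-orbit with $z_t=x_t$ for $t$ near $-\infty$ and $z_t=x_{t-\Delta}$ for $t$ near $+\infty$, where $\Delta\in\Z$. Then
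\[
\|\Delta\alpha\|\le C\sum_t\delta_t^2 ,
\]
where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
For the pseudo-orbit $(z_t)$, let $J(t)\le\infty$ be the supremum of the $J$ for which $t$ is $J$-quiet, and put $\theta(t)=\Theta^0_{J(t)}(t)$. Let $J=\min\{J(t),J(t-1)\}$. By \eqref{tail} and Lemma \ref{freq},
\begin{equation}\label{onestep}
\|\theta(t)-\theta(t-1)-\alpha\|\le28\cdot256^{-J-1}.
\end{equation}
If $J=\infty$, passing to the limit shows that the left side vanishes.

If $J(t)=j<\infty$, there is $s\in[t-4^{j+7},t]$ with $\delta_s>6^{-j-4}$. The number of such times $t$ is therefore at most
\[
(4^{j+7}+1)\,36^{j+4}\sum_s\delta_s^2\le C\,144^j\sum_s\delta_s^2 .
\]
Summing \eqref{onestep}, we obtain
\begin{equation}\label{total}
\sum_t\|\theta(t)-\theta(t-1)-\alpha\|\le C\sum_{j\ge0}\Big(\frac{144}{256}\Big)^j\sum_s\delta_s^2\le C\sum_s\delta_s^2 .
\end{equation}

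Let $\theta^x$ be the corresponding function for the orbit $(x_t)$. By \eqref{onestep}, $\theta^x(t)=\theta^x(0)+t\alpha$ modulo $1$. For $t$ near $-\infty$ we have $\theta(t)=\theta^x(t)$.

Comparing clocks shows that $6$ divides $\Delta$. For fixed $J$ and large $t$, the quantity $\Theta^0_J(t)$ for $(z_t)$ therefore equals $\Theta^0_J(t-\Delta)$ for $(x_t)$. Also $J(t)\to\infty$ as $t\to+\infty$. By \eqref{tail}, $\theta(t)-\theta^x(t-\Delta)\to0$.

So, in $\T$, the sequence $\theta(t)-t\alpha$ starts at $\theta^x(0)$ and tends to $\theta^x(0)-\Delta\alpha$. The proposition follows from \eqref{total}.
\end{proof}

\subsection{Existence of an orbit}

\begin{lemma}\label{exist}
There is a nonempty compact set $K\subset\B$ with $f(K)=K$.
\end{lemma}

\begin{proof}
It suffices to find a forward orbit which stays in $\B$, and to take its $\omega$-limit set.

We run the machine on three infinite stacks from time $1$, with $\zeta=0$. For $j\ge0$ let $W_{-2^j}$ be the record with $e=p=1$, $b=\bar b_j$ and all other entries $0$. At time $1$, let stack $0$ hold $W_{-1},W_{-2},W_{-4},\dots$ from the top down. The other two stacks are arbitrary.

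Call an arc $[\tau,\tau']$ \emph{current} at time $t$ if $\tau<t\le\tau'$. We claim two things for every $t\ge1$.
\begin{itemize}
\item Before step $t$, each stack begins with the records $W_\tau$ of the current arcs $[\tau,\tau']$ of its colour, in increasing order of level.
\item Step $t$ satisfies (R1)--(R4) for all $J$.
\end{itemize}
The first statement holds at $t=1$, when the current arcs are $[-2^j,2^j]$. Assume it at a time $t$ of level $j$, and assume the second statement at the times $1,\dots,t-1$.

Condition (R1) holds by definition if $j=0$, and by the argument of Step 1 in Lemma \ref{sync} if $j\geq1$. By \eqref{mid}, the current arcs of level less than $j$ have colour $t$. So the current arc of level $j$, whose colour is $t-2^j$, is on top of its stack. This is (R2). The entry $e$ alternates along level $j$, starting from $e_{-2^j}=1$, which gives (R3). If $e_t=1$, the current arc of level $j+1$ starts at $t-2^j$ and has colour $t+2^j$. It is on top of that stack, which is (R4). Finally, $W_t$ is pushed on a stack whose current arcs have level greater than $j$. So the first statement holds at time $t+1$, and the claim is proved.

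In this run $b_t=\bar b_{\ell(t)}$. Formula \eqref{phase} makes sense for all $t\ge0$ and all $J$. The proof of Lemma \ref{incr} uses only (R2)--(R4) at time $t$, so it applies for $t\ge1$. Letting $J\to\infty$, we get
\[
\Theta^i_\infty(t)=\Theta^i_\infty(t-1)+\alpha_i-o^i_t,\qquad \Theta^i_\infty(t)\in[0,12].
\]
Encode a stack $(R^{(1)},R^{(2)},\dots)$ by the point $2\sum_k3^{-k}R^{(k)}\in Q_{R^{(1)}}$. At time $t$ set $r^i=\Theta^i_\infty(t-1)$, and start with $\xi=2$ at time $1$. This is a forward orbit of $f$ in $\B$.
\end{proof}

Since $L\ge0$ and $L$ vanishes along the curves $t\mapsto\varphi_t(x)$, $x\in K$, we have $c(L)=0$. Moreover, every orbit in $K$ satisfies
\begin{equation}\label{zero}
F_n(x_k,x_{k+n})=0\qquad(k\in\Z,\ n\ge1).
\end{equation}

\subsection{A lower bound for the action}

In view of Theorem \ref{th3}, we allow the time variable to move at non-constant speed. For a curve $(\gamma,s):[0,T]\to M\times\R$, let
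\[
A(\gamma,s)=\int_0^T\Big(\tfrac12|\dot\gamma-\dot sX(\gamma,s)|^2+\tfrac12(\dot s-1)^2+U(\gamma,s)\Big)dt .
\]
When $s(t)=t$, this is the action of $\gamma$ for $L$.

\begin{proposition}\label{action}
There is $c\in(0,\frac16]$ with the following property. If $(x_t)$ is an orbit in $K$ and $(\gamma,s)$ joins $(x_k,0)$ to $(x_l,n)$, where $n\ge1$ is an integer, then
\[
A(\gamma,s)\ge c\,\|(n+k-l)\alpha\| .
\]
\end{proposition}

\begin{proof}
Shifting the index does not affect the statement, so we may assume that $x_t$ has clock $t\bmod 6$. Since $\|\cdot\|\le\frac12$ and $c$ may be decreased, we may also assume that $A=A(\gamma,s)$ is smaller than a fixed small constant, and in particular that $A\le\frac1{12}$.

By the Cauchy-Schwarz inequality, for $t<t'$,
\begin{equation}\label{speed}
|s(t')-s(t)-(t'-t)|\le\sqrt{2A(t'-t)}\le\tfrac12(t'-t)+A .
\end{equation}
For $0\le i<n$ let $\tau_i$ be the first time at which $s=i$, and put $\tau_n=T$. Let $A_i$ be the action on $[\tau_i,\tau_{i+1}]$. By \eqref{speed}, this interval has length at most $3$, and $s-i\in[-1,2]$ on it. It also contains a subinterval of length at least $\frac16$ on which $s-i\in[\frac13,\frac23]$.

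On $[\tau_i,\tau_{i+1}]$ put $\eta=\varphi_{s-i}^{-1}(\gamma)$. Then
\[
\dot\gamma-\dot sX(\gamma,s)=d\varphi_{s-i}(\eta)\,\dot\eta ,
\]
so $\eta$ has length at most $C\sqrt{A_i}$. It joins $\gamma(\tau_i)$ to $f^{-1}(\gamma(\tau_{i+1}))$. Hence
\begin{equation}\label{jump}
d\big(\gamma(\tau_{i+1}),f(\gamma(\tau_i))\big)\le C\sqrt{A_i}.
\end{equation}
On the subinterval above, $U(\gamma,s)=V(\eta)$. So $V(\eta)\le6A_i$ at some time. If $A$ is small, $\eta$ is then close to $\B$ at that time, and consequently $\gamma(\tau_i)\in\B^+$.

Put $\Delta=n+k-l$ and define
\[
z_t=x_t\ \ (t\le k),\qquad z_{k+i}=\gamma(\tau_i)\ \ (0\le i\le n),\qquad z_t=x_{t-\Delta}\ \ (t\ge k+n).
\]
For small $A$, \eqref{jump} gives $\delta_t\le6^{-3}$. The clock then advances by one at each step, so $(z_t)$ is a pseudo-orbit. By \eqref{jump}, $\sum\delta_t^2\le CA$. Proposition \ref{drift} completes the proof.
\end{proof}

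\section{Rotations, necessity, and the Mather quotient}

\subsection{Rotations of tori}

\begin{proof}[Proof of Theorem \ref{th2}]
Apply Section 4 to each of the $m$ coordinates of $\alpha$. Let $L$ be the sum of the resulting Lagrangians on the product of the tori. It satisfies (H1)--(H4), $L\ge0$ and $c(L)=0$, and its minimal action is the sum of those of the factors.

The product of the sets $K$ is compact and invariant under the product map. By Birkhoff's recurrence theorem it contains an orbit $(x_k)$ with $x_{n_i}\to x_0$ for some $n_i\to+\infty$. Proposition \ref{action}, applied in each factor, gives the inequality in \eqref{key}. By \eqref{zero},
\begin{equation}\label{return}
0\le F_{n_i+l-k}(x_k,x_l)\le\Lambda\,d(x_{n_i+l},x_l)\to0 .
\end{equation}
In particular $h(x_0,x_l)=0$.

Let $G$ be the group given by Proposition \ref{group} for this Lagrangian. For large $n$ we have $F_n(x_0,x_n)=0$ and $F_{n+k}(x_0,x_n)\ge c\|k\alpha\|$. By \eqref{metric}, $D(\iota(k),0)\ge c\|k\alpha\|$. Hence there is a continuous homomorphism
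\begin{equation}\label{chi}
\chi:G\to\T^m,\qquad\chi(\iota(k))=k\alpha .
\end{equation}

Assume now that $\Z\alpha$ is dense. Then $\chi$ is onto, hence open. Define
\[
w_\phi=\min_{\chi(g)=\phi}E_g(x_0,\cdot).
\]
This is a Lipschitz function, and $T_1w_\phi=w_{\phi+\alpha}$ by Proposition \ref{group}(3). Since $D$ is invariant,
\[
\|w_\phi-w_{\phi'}\|_\infty\le\min\{D(g,0):\chi(g)=\phi-\phi'\}.
\]
The right side tends to $0$ with $\phi-\phi'$, because $\chi$ is open. So $\phi\mapsto w_\phi$ is continuous.

Passing to the limit in \eqref{key} gives $E_g(x_0,x_l)\ge c\|\chi(g)-l\alpha\|$, so $w_\phi(x_l)\ge c\|\phi-l\alpha\|$. As $\min_gE_g(x_0,x_l)=h(x_0,x_l)=0$, it also gives $w_{l\alpha}(x_l)=0$. Hence $\|w_\phi-w_{l\alpha}\|_\infty\ge c\|\phi-l\alpha\|$. By density, $\|w_\phi-w_{\phi'}\|_\infty\ge c\|\phi-\phi'\|$ for all $\phi,\phi'$, which proves injectivity.
\end{proof}

\subsection{Necessity of the condition on the sets of times}

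\begin{proof}[End of the proof of Theorem \ref{th1}]
Clearly (2) implies (3). We show that (3) fails if (1) does.

Suppose first that some $k$ belongs to infinitely many $S_n$. On $\T$ take
\[
L=\tfrac12v^2+\varepsilon^2\sin^2\pi x,\qquad u=0,\qquad 0<\varepsilon<\frac1{4k}.
\]
Then $T_ku(\frac12)\le k\varepsilon^2<\varepsilon/4$. A curve of duration $N$ which ends at $\frac12$ and stays in $[\frac14,\frac34]$ has action at least $N\varepsilon^2/2$. If it does not stay there, its action is at least $\varepsilon/4$, since $L\ge\varepsilon|v|$ on that interval. Hence $\bar u(\frac12,0)\ge\varepsilon/4$, and (3) fails.

Suppose next that infinitely many $S_n$ miss a Bohr set $\mathcal N(\alpha,l,\varepsilon)$. Take the Lagrangian of Theorem \ref{th2} for this $\alpha$, and let $u=\Lambda\,d(x_0,\cdot)$. The Lipschitz bound gives $T_ku=F_k(x_0,\cdot)$ for all $k\ge1$. By \eqref{key},
\[
\tilde T^0_{S_n}u(x_l)\ge c\varepsilon
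\]
for infinitely many $n$. On the other hand, $\bar u(x_l,0)\le u(x_0)+h(x_0,x_l)=0$. So (3) fails again.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The set $\Z\alpha$ is covered by finitely many $\varepsilon$-balls with centres $k_1\alpha,\dots,k_r\alpha$. For any integer $k$, one of the integers $k-k_j$ therefore lies in $\mathcal N(\alpha,l,\varepsilon)$. So Bohr sets have bounded gaps, and the stated conditions imply (1).

Conversely, suppose that $q_n-p_n\le q-2$ for some $q$ and infinitely many $n$. Then some residue class modulo $q$ is missed by infinitely many $S_n$, and a residue class is a Bohr set. The condition $p_n\to+\infty$ is part of (1).
\end{proof}

\subsection{The Mather quotient}

\begin{proof}[Proof of Theorem \ref{th3}]
Take $m=1$ and $\alpha$ irrational. Let $M,X,U$ be as in Section 4, and let $(x_k)$, $(n_i)$, $G$, $\chi$ be as in the proof of Theorem \ref{th2}. On $M\times M\times\T$, with coordinates $(x,x',s)$, consider
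\[
L_a=\tfrac12|\dot x-\dot sX(x,s)|^2+\tfrac12|\dot x'-\dot sX(x',s)|^2+\tfrac12(\dot s-1)^2+U(x,s)+U(x',s).
\]
It is $C^\infty$ and quadratic in the velocities with a positive definite leading part, so (H2) and (H3) hold. It is nonnegative and vanishes along $t\mapsto(\varphi_t(x_0),\varphi_t(x_0),t)$, so $c(L_a)=0$. Put $Z_k=(x_0,x_k,0)$. We claim that
\begin{equation}\label{twosided}
\tfrac c2\,\|(k-l)\alpha\|\le h^a(Z_k,Z_l)\le D(\iota(k),\iota(l)).
\end{equation}

For the upper bound, use curves with $s(t)=t$. They give
\[
h^a(Z_k,Z_l)\le\liminf_i\big(F_{n_i}(x_0,x_0)+F_{n_i}(x_k,x_l)\big).
\]
By \eqref{return}, both $F_{n_i}(x_0,x_0)$ and $F_{n_i+l-k}(x_k,x_l)$ tend to $0$. The upper bound now follows from \eqref{metric}.

For the lower bound, consider a curve from $Z_k$ to $Z_l$ of duration $T\ge3$ and action $A$. Since $c\le\frac16$, we may assume $A\le\frac1{12}$. By \eqref{speed}, a lift of $s$ increases along the curve by an integer $n\ge1$. Proposition \ref{action} applies to each of the projections $(x,s)$ and $(x',s)$, and gives
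\[
A\ge c\|n\alpha\|,\qquad A\ge c\|(n+k-l)\alpha\| .
\]
Hence $2A\ge c\|(k-l)\alpha\|$, and \eqref{twosided} is proved.

Taking $k=l$ in \eqref{twosided} shows that $Z_k$ lies in the projected Aubry set. The Mather quotient is compact, hence complete. So \eqref{twosided} shows that the map sending $\iota(k)$ to the class of $Z_k$ extends to a Lipschitz map $Z$ from $G$ to the Mather quotient, with
\begin{equation}\label{last}
\delta_M(Z(g),Z(g'))\ge c\,\|\chi(g)-\chi(g')\| .
\end{equation}
The character $\chi$ in \eqref{chi} maps $G$ onto $\T$, so it is not trivial on $G^0$. By \eqref{last}, the connected set $Z(G^0)$ has more than one point.

Finally, \eqref{last} shows that $Z(g)\mapsto\chi(g)$ is a well-defined Lipschitz map from $Z(G)$ onto $\T$. Therefore $Z(G)$ has positive one-dimensional Hausdorff measure.
\end{proof}

\end{document}
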